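\documentclass[reqno,12pt]{amsart}

\usepackage{amsfonts,amsthm,amsmath,amssymb}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\cM}{\mathcal{M}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\PGL}{PGL}

\begin{document}

\title[Rational curves and the Jacobian criterion]
{Rational curves on smooth hypersurfaces\\ and the Jacobian criterion}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We give a short algebraic proof of the theorem of Browning and Vishe that the
rational curves of given degree on a smooth complex hypersurface of low degree
form an irreducible family of the expected dimension.
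\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Rational curves of fixed degree on a hypersurface are the solutions of an
explicit system of polynomial equations. One would like to know whether these
equations are independent, and whether their solution set is irreducible. For
arbitrary smooth hypersurfaces in many variables, both questions have been
answered by counting points over finite fields. In this note we show that it is
enough to examine the Jacobian matrix of the system.

Fix a smooth complex hypersurface $X\subset\PP^n$ of degree $d\geq 3$. For
$e\geq 1$, write $\cM_{0,0}(X,e)$ for the space of degree $e$ morphisms
$\PP^1\to X$, taken up to reparameterisation. Its expected dimension is
\begin{equation}\label{eq:expected}
\overline\mu=(n+1-d)e+n-4.
\end{equation}
For general $X$, the space was shown to be irreducible of this dimension by
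Harris, Roth and Starr \cite{HRS} when $2d<n+1$, and by Riedl and Yang
\cite{RY} when $d\leq n-2$. No generality assumption is needed for cubics with
$n>4$, by work of Coskun and Starr \cite{CS}, or when $d\leq (e+n)/(e+1)$, by
work of Beheshti and Riedl \cite{BR}.

Browning and Vishe \cite[Thm.~1.1]{BV} treated every smooth $X$ and every $e$,
under the hypothesis
\begin{equation}\label{eq:BV}
n\geq 2^{d-1}(5d-4).
\end{equation}
Browning and Sawin \cite{BS} later replaced $5d-4$ by $2d-1$, and Hase-Liu
\cite{HL1} recast the argument geometrically and extended it to curves of higher
genus. We recover the theorem of Browning and Vishe in the following form.

\begin{theorem}\label{thm:main}
Suppose that $d\geq 3$ and $n+1\geq 2d(d-1)$. For every smooth complex
hypersurface $X\subset\PP^n$ of degree $d$ and every $e\geq 1$, the space
$\cM_{0,0}(X,e)$ is non-empty and irreducible, and its dimension is
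$\overline\mu$.
\end{theorem}

This covers the whole of the range \eqref{eq:BV}, since $2^{d-1}\geq d$ and
$5d-4\geq 2(d-1)$. For quintics, for example, it asks for $n\geq 39$ rather
than $n\geq 336$.

The proofs in \cite{BV,BS,HL1} follow a strategy proposed by Ellenberg and
Venkatesh. They spread $X$ out to a finite field, apply the circle method, with
Weyl differencing and a shrinking lemma on the minor arcs, and conclude with the
Lang--Weil estimate. We use none of these steps and stay over $\CC$. The tuples
of binary forms of degree $e$ satisfying the equation of $X$ make up an affine
cone. We check that this cone is a complete intersection which is smooth in
codimension one. It is then normal and connected, and so irreducible. The only
thing to be estimated is the locus $Z_\alpha$ on which the rows of the Jacobian
matrix satisfy a given linear relation $\alpha$. We bound its dimension by
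exhibiting a linear space which meets it only at the origin: the space of tuples
vanishing to high order at a general point of $\PP^1$.

The closest earlier work is Hase-Liu's version \cite{HL2} of Birch's theorem
over function fields, which needs only quadratically many variables. The loci
$Z_\alpha$ appear there, as they do for diagonal forms in work of Pugin
\cite{Pugin} and Sawin \cite{Sawin}, because they control exponential sums
through the cohomological estimates of Deligne and Katz. Our
Lemma~\ref{lem:rank} says, in the language of \cite[\S 2]{HL2}, that $\alpha$
has full multiplication rank. Our Lemma~\ref{lem:slice} is a characteristic zero
counterpart of the codimension bound in \cite[\S 4]{HL2}. That bound is proved by
locating the pivots of a Hankel matrix and degenerating the Jacobian ideal, and
it is trivial when $e+1<2(d-1)$. Here a Wronskian replaces both steps and handles
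all $e$ at once. Mishra \cite[\S 1]{Mishra} reports that forthcoming work of
Hase-Liu, based on \cite{HL2}, treats spaces of morphisms in a quadratic range.
We have not seen that work, and we claim no priority for the order of magnitude
of our bound. Two further devices are borrowed. Proving irreducibility through
connectedness and normality is familiar from the study of Fano schemes of linear
spaces (cf.\ \cite{BR}), and bounding a cone by means of a linear section on
which the gradient cannot vanish is a step in the work of Birch \cite{Birch}
(cf.\ \cite[\S 5]{BV}).

\section{Passing to the affine cone}\label{sec:cone}

In this section we reduce Theorem~\ref{thm:main} to a bound for the dimension of
a critical locus. Besides the Jacobian criterion and the theorem on the
dimension of fibres, the paper relies on two textbook facts.

\begin{itemize}
\item[(A)] If $Y\subset\Aff^N$ is closed and irreducible, then each irreducible
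component of the subset of $Y$ cut out by $r$ polynomials has dimension at least
$\dim Y-r$ (see \cite[Prop.~I.7.1]{Hartshorne}).
\item[(B)] A subscheme of $\Aff^N$ which is defined by $r$ polynomials, has pure
dimension $N-r$, and is smooth outside a subset of codimension at least $2$, is
normal. This is Serre's criterion (see \cite[Prop.~II.8.23]{Hartshorne}).
\end{itemize}

Let $F\in\CC[x_0,\dots,x_n]$ be a form of degree $d$ defining $X$, and put
$F_i=\partial F/\partial x_i$. By Euler's identity, the smoothness of $X$ means
that
\begin{equation}\label{eq:smooth}
F_0(x)=\dots=F_n(x)=0\quad\Longrightarrow\quad x=0,
\end{equation}
for $x\in\CC^{n+1}$.

Let $V_j$ be the vector space of complex binary forms of degree $j$, which has
dimension $j+1$. For $e\geq 0$ we consider the polynomial map
$$
\Phi_e\colon V_e^{n+1}\to V_{de},\qquad f=(f_0,\dots,f_n)\mapsto F(f),
$$
and its scheme-theoretic fibre $C_e=\Phi_e^{-1}(0)$. This fibre is defined by
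$de+1$ forms of degree $d$. It is therefore a cone containing the origin, and in
particular it is connected. By (A), each of its irreducible components has
dimension at least
\begin{equation}\label{eq:mu}
\mu_e=(n+1)(e+1)-(de+1)=(n+1-d)e+n.
\end{equation}

Now let $e\geq 1$, and let $U_e\subset V_e^{n+1}$ be the open set of tuples with
no common zero on $\PP^1$. The space $\Mor_e(\PP^1,X)$ of degree $e$ morphisms is
the quotient of $C_e\cap U_e$ by scalars. In turn, $\cM_{0,0}(X,e)$ is the
quotient of $\Mor_e(\PP^1,X)$ by the three-dimensional group $\PGL_2$, which acts
with finite stabilisers. Since $\overline\mu=\mu_e-4$, our task is to show that
$C_e\cap U_e$ is non-empty and irreducible of dimension $\mu_e$.

The derivative of $\Phi_e$ at $f$ is the linear map
\begin{equation}\label{eq:derivative}
V_e^{n+1}\to V_{de},\qquad (g_0,\dots,g_n)\mapsto\sum_{i=0}^n g_iF_i(f).
\end{equation}
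Let $\Sigma_e$ be the closed subset of $U_e$ on which this map fails to be
surjective. Note that the points of $\Sigma_e$ are not required to satisfy
$F(f)=0$. The following estimate will be proved in \S\ref{sec:critical}.

\begin{theorem}\label{thm:critical}
Let $F$ be a form of degree $d\geq 3$ satisfying \eqref{eq:smooth}, and let
$e\geq 1$. Then
$$
\dim\Sigma_e\leq de+\frac{d-2}{d-1}\,(n+1)(e+1).
$$
\end{theorem}

\begin{proof}[Deduction of Theorem~\ref{thm:main}]
We first show by induction on $e$ that $\dim C_e=\mu_e$. The scheme $C_0$ is the
affine cone over $X$, which has dimension $n=\mu_0$. Let $e\geq 1$ and assume
that $\dim C_{e-1}=\mu_{e-1}$.

Any $f\in C_e\setminus U_e$ can be written as $\ell f'$, with
$0\neq\ell\in V_1$ and $f'\in V_{e-1}^{n+1}$. Since $F(f)=\ell^dF(f')$, we have
$f'\in C_{e-1}$. Thus $C_e\setminus U_e$ lies in the image of
$V_1\times C_{e-1}$, and so
$$
\dim(C_e\setminus U_e)\leq\mu_{e-1}+2=\mu_e-(n-1-d)\leq\mu_e-2,
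$$
because $n+1\geq 2d(d-1)\geq 4d$. Moreover, Theorem~\ref{thm:critical} and
\eqref{eq:mu} give
$$
\mu_e-\dim\Sigma_e\geq\frac{(n+1)(e+1)}{d-1}-2de-1\geq 2d-1\geq 2.
$$
Hence the closed subset
$$
S=(C_e\setminus U_e)\cup(C_e\cap\Sigma_e)
$$
of $C_e$ has dimension at most $\mu_e-2$, and it contains no irreducible
component of $C_e$. At each point of $C_e\setminus S$ the map
\eqref{eq:derivative} is surjective, so that $C_e$ is smooth of dimension $\mu_e$
there, by the Jacobian criterion. It follows that $C_e$ has pure dimension
$\mu_e$, which completes the induction.

For each $e\geq 1$ we have also seen that the singular locus of $C_e$ lies in
$S$, and so (B) shows that $C_e$ is normal. The irreducible components of a
normal scheme are disjoint, and $C_e$ is connected. Therefore $C_e$ is
irreducible. Its open subset $C_e\cap U_e$ contains the non-empty set
$C_e\setminus S$, and so it too is irreducible of dimension $\mu_e$.
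\end{proof}

\section{Linear systems of binary forms}

We shall need two classical facts about binary forms, whose proofs we include.

\begin{lemma}\label{lem:coprime}
If $g\in V_a$ and $h\in V_b$ are non-zero and have no common zero on $\PP^1$,
then $gV_b+hV_a=V_{a+b}$.
\end{lemma}

\begin{proof}
As $g$ and $h$ are coprime, $gV_b\cap hV_a$ is spanned by $gh$. The sum therefore
has dimension $(b+1)+(a+1)-1=\dim V_{a+b}$.
\end{proof}

\begin{lemma}\label{lem:wronskian}
Let $K\subset V_b$ be a subspace of dimension $r\geq 1$. Then there is a point
$p\in\PP^1$ at which no non-zero element of $K$ vanishes to order $r$ or more.
\end{lemma}

\begin{proof}
View the elements of $K$ as polynomials in an affine coordinate $t$, and choose a
basis $h_1,\dots,h_r$ of monic polynomials with distinct degrees
$a_1,\dots,a_r$. Let $W=\det(h_j^{(i)})$ be their Wronskian, where $0\leq i<r$
and $1\leq j\leq r$. The coefficient of $t^{a_1+\dots+a_r-r(r-1)/2}$ in $W$ is
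$$
\det\bigl(a_j(a_j-1)\cdots(a_j-i+1)\bigr)=\det\bigl(a_j^i\bigr)
=\prod_{j<k}(a_k-a_j)\neq 0.
$$
Hence $W(p)\neq 0$ for some $p\in\CC$. This says that the map
$h\mapsto(h(p),h'(p),\dots,h^{(r-1)}(p))$ is injective on $K$.
\end{proof}

Lemma~\ref{lem:wronskian} fails in positive characteristic, so that it is a real
advantage not to have passed to a finite field. For the same reason, our argument
bypasses the intermediate point count \cite[Thm.~2.1]{BV} and does not reprove
it.

\section{The dimension of the critical locus}\label{sec:critical}

It remains to prove Theorem~\ref{thm:critical}. Fix $e\geq 1$. To a non-zero
linear functional $\alpha\colon V_{de}\to\CC$ we attach the vector space
$$
K_\alpha=\left\{h\in V_{(d-1)e}:\ \alpha(gh)=0\text{ for all }g\in V_e\right\}
$$
and the closed cone
$$
Z_\alpha=\left\{f\in V_e^{n+1}:\ F_0(f),\dots,F_n(f)\in K_\alpha\right\}.
$$
Thus $f\in Z_\alpha$ if and only if $\alpha$ annihilates the image of
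\eqref{eq:derivative}, and $\Sigma_e$ is the union of the sets
$Z_\alpha\cap U_e$. Only those $\alpha$ for which $Z_\alpha$ meets $U_e$ need be
considered.

\begin{lemma}\label{lem:rank}
If $Z_\alpha$ meets $U_e$, then $\dim K_\alpha=(d-2)e$.
\end{lemma}

\begin{proof}
The space $K_\alpha$ is the right kernel of the pairing
$$
V_e\times V_{(d-1)e}\to\CC,\qquad(g,h)\mapsto\alpha(gh).
$$
Since $\dim V_{(d-1)e}-\dim V_e=(d-2)e$, it is enough to show that the left kernel
is zero. Suppose that it contains $g\neq 0$, and take $f\in Z_\alpha\cap U_e$. By
\eqref{eq:smooth}, the forms $F_i(f)\in K_\alpha$ have no common zero on $\PP^1$.
A general linear combination $h\in K_\alpha$ of these forms is therefore non-zero
at each of the finitely many zeros of $g$. Now $\alpha$ annihilates both
$gV_{(d-1)e}$ and $hV_e$. Lemma~\ref{lem:coprime} gives $\alpha=0$, which is a
contradiction.
\end{proof}

Let $m$ be the least integer such that $(d-1)m\geq(d-2)e$. Then
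$(d-1)m\leq(d-2)e+d-2$, or equivalently
\begin{equation}\label{eq:m}
m\leq\frac{d-2}{d-1}\,(e+1).
\end{equation}

\begin{lemma}\label{lem:slice}
If $Z_\alpha$ meets $U_e$, then $\dim Z_\alpha\leq(n+1)m$.
\end{lemma}

\begin{proof}
By Lemmas~\ref{lem:wronskian} and~\ref{lem:rank}, there is a point $p\in\PP^1$ at
which no non-zero element of $K_\alpha$ vanishes to order $(d-2)e$ or more. Let
$L\subset V_e^{n+1}$ be the space of tuples whose entries all vanish to order at
least $m$ at $p$. It is defined by $(n+1)m$ linear equations.

Suppose that $f\in Z_\alpha\cap L$. Since $F_i$ is homogeneous of degree $d-1$,
the form $F_i(f)$ vanishes at $p$ to order at least $(d-1)m\geq(d-2)e$. But it
belongs to $K_\alpha$, and so it is identically zero. This holds for every $i$,
whence $f=0$ by \eqref{eq:smooth}. Thus $Z_\alpha\cap L=\{0\}$.

Each irreducible component $Y$ of $Z_\alpha$ is itself a closed cone, and so
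contains the origin. Hence $Y\cap L=\{0\}$, and (A) yields
$0\geq\dim Y-(n+1)m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:critical}]
Up to scalars, the non-zero functionals on $V_{de}$ form a projective space
$\PP^{de}$. Consider the closed subset
$$
I=\left\{(f,[\alpha])\in U_e\times\PP^{de}:\ f\in Z_\alpha\right\}
$$
of $U_e\times\PP^{de}$. Its image under the first projection is $\Sigma_e$. The
fibre of the second projection over $[\alpha]$ is $Z_\alpha\cap U_e$, which is
either empty or of dimension at most $(n+1)m$, by Lemma~\ref{lem:slice}.
Therefore
$$
\dim\Sigma_e\leq\dim I\leq de+(n+1)m,
$$
and the theorem follows from \eqref{eq:m}.
\end{proof}

\end{document}
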